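\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\renewcommand\gg{\mathfrak g}
\newcommand\uu{\mathfrak u}
\newcommand\gl{\mathfrak{gl}}
\newcommand\OO{\mathcal O}
\newcommand\PP{\mathcal P}
\newcommand\quo{/\!/}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\St}{St}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rems}[equation]{Remarks}

\title{Finiteness of Orbits without Separability}
\author{Claude}
\date{Autonomous unpublished manuscript}
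\subjclass[2020]{20G15, 14L24, 14L30, 17B08}
\keywords{Reductive group actions, separability, unipotent classes, nilpotent orbits}

\begin{document}

\begin{abstract}
Let a connected reductive group $G$ act on an irreducible affine variety $X$ over an algebraically closed field of any characteristic, and let $x$ be a smooth point with closed orbit. We prove that if the stabilizer of $x$ has the same rank as that of a general point, then only finitely many orbits have $x$ in their closure. Their number is at most the number of elements of square $1$ in the Weyl group of the stabilizer. No separability hypothesis is needed. The result comes from a finiteness criterion which involves only the weights of the tangent space at $x$.

The proof is a dimension count. It contains as special cases Lusztig's finiteness theorem for unipotent classes, Guralnick's theorem on intersections of classes with reductive subgroups, and the finiteness of nilpotent orbits in $\Lie G$ and its dual. In bad characteristic these were obtained from Deligne--Lusztig theory or by classification. We also show that Vinberg's finiteness theorem holds for all cyclic gradings of a simple adjoint group if and only if the characteristic is good.
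\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $G$ be a connected reductive algebraic group over an algebraically closed field $k$ of characteristic $p\geq 0$, with Lie algebra $\gg$. Let $X$ be an affine $G$-variety. If $x\in X$ has a closed orbit, then the fibre through $x$ of the quotient map $X\to X\quo G$ is
\[
F_x=\{y\in X\mid x\in\overline{G\cdot y}\}.
\]
A basic problem is to decide when $F_x$ is a finite union of orbits. For the conjugation action on $X=G$, the fibre $F_1$ is the unipotent variety. For $X=\gg$, the fibre $F_0$ is the nilpotent cone.

The standard tool for this problem is Richardson's tangent space argument \cite{rich67}, which requires certain orbit maps to be separable. Bate, Martin, R\"ohrle and Tange \cite{BMRT} showed that separability is automatic for conjugation and adjoint actions when $p$ is very good. They also showed that without it, finiteness statements proved by Richardson's method can fail \cite[Thms.~1.2 and 1.5]{BMRT}.

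Some of these statements do survive in bad characteristic, but their proofs are difficult and have little in common. Lusztig \cite{lusztig} used Deligne--Lusztig characters to prove that $G$ has finitely many unipotent classes. Guralnick \cite{guralnick} deduced from this that a conjugacy class meets a reductive subgroup in finitely many classes. For nilpotent orbits in $\gg$, finiteness was established one type at a time, notably by Hesselink \cite{hesselink} for the classical groups; the last cases required computer calculations by Holt and Spaltenstein \cite{HS}. For the dual $\gg^*$, the case analysis was completed by Xue \cite{xue}.

The purpose of this paper is to prove a general finiteness theorem in which separability plays no part. Given a maximal torus $S$ of the stabilizer $C=C_G(x)$, write $W_x=N_C(S)/C_C(S)$. The rank of an algebraic group is the dimension of its maximal tori. Our first main result is the following.

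\begin{thm}
\label{thm:rank}
Let $X$ be an irreducible affine $G$-variety and let $x$ be a smooth point of $X$ with closed orbit. Suppose that $\rank C_G(y)\geq\rank C_G(x)$ for all $y$ in a dense subset of $X$. Then
\begin{itemize}
\item[(a)] $F_x$ is a finite union of $G$-orbits, and the number of orbits is at most the number of $w\in W_x$ with $w^2=1$;
\item[(b)] $F_x$ is irreducible, and its dense orbit has the largest dimension of any orbit in $X$.
\end{itemize}
\end{thm}

In particular, if $X$ is smooth and a general point is fixed by a maximal torus of $G$, then every fibre of $X\to X\quo G$ is a finite union of orbits. In characteristic zero, Luna's slice theorem reduces such statements to the case of a module. This route is closed in positive characteristic, where \'etale slices need not exist at inseparable orbits (cf.\ \cite{BaRi}).

We derive Theorem \ref{thm:rank} from a criterion which applies to singular varieties as well. If $M$ is a module for a torus $S$ and $\lambda,\mu$ are cocharacters of $S$, let $M_{\lambda,\mu}$ be the sum of the weight spaces of $M$ whose weights are strictly positive on both $\lambda$ and $\mu$.

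\begin{thm}
\label{thm:weights}
Let $X$ be an affine $G$-variety, let $x\in X$ have closed orbit, and let $S$ be a maximal torus of $C_G(x)$. Suppose that
\begin{equation}
\label{eqn:star}
\dim (T_xX)_{\lambda,\mu}\leq\dim\gg_{\lambda,\mu}
\quad\text{for all cocharacters $\lambda,\mu$ of $S$.}
\end{equation}
Then the number of $G$-orbits in $F_x$ is at most the number of $w\in W_x$ with $w^2=1$.
\end{thm}

The proof compares two estimates for the dimension of an attracting set in an orbit closure. The upper estimate adapts Steinberg's variety of triples \cite{st76}. The lower estimate comes from degenerating the graph of a one-parameter group, a construction used by Drinfeld and Gaitsgory \cite{DG} to study hyperbolic localization. Our main observation is that the two estimates meet. Each orbit then contributes a component of top dimension to the variety of triples, and there are only finitely many components.

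Condition \eqref{eqn:star} is visibly satisfied by the conjugation action. It is also satisfied at the origin of any $G$-module \emph{of root type}. By this we mean a module whose non-zero weights, listed with multiplicity, are positive rational multiples of pairwise distinct roots. Both $\gg$ and $\gg^*$ are of root type.

\begin{cor}
\label{cor:classical}
\begin{itemize}
\item[(a)] Let $H$ be a reductive subgroup of $\GL_d(k)$, possibly non-connected. Then only finitely many conjugacy classes of $H$ have a given characteristic polynomial.
\item[(b)] Let $V$ be a $G$-module of root type. Then every fibre of $V\to V\quo G$ is irreducible and is a finite union of orbits.
\end{itemize}
\end{cor}

Part (a) contains the theorems of Lusztig and Guralnick, and part (b) contains the finiteness theorems for $\gg$ and $\gg^*$. These special cases are of course known. What is new about them is a common proof which uses no character theory, no classification and no computation.

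The hypotheses above are sufficient for finiteness, but they are not necessary. Cyclic gradings give the best known further examples, and here we find that the characteristic does matter. Suppose $G$ is simple of adjoint type. A homomorphism of group schemes $\mu_m\to\Aut G$ defines a grading $\gg=\bigoplus_{i\in\mathbb Z/m}\gg_i$ and a connected reductive subgroup $G_0$ with Lie algebra $\gg_0$. Put
\[
\mathcal N_1=\{e\in\gg_1\mid 0\in\overline{G_0\cdot e}\}.
\]
Vinberg \cite{vinberg} proved that $G_0$ has finitely many orbits in $\mathcal N_1$ when $p=0$, and Levy \cite{levy} developed the theory for good primes not dividing $m$. Recently Premet and Thomas \cite[Prop.~3.3.1]{PT} found a grading of $E_8$ with $m=p=2$ for which there are infinitely many orbits. We determine exactly which characteristics allow this.

\begin{thm}
\label{thm:graded}
Let $G$ be simple of adjoint type.
\begin{itemize}
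\item[(a)] If $p$ is good for $G$ or $p$ does not divide $m$, then $\mathcal N_1$ is a finite union of $G_0$-orbits.
\item[(b)] If $p$ is bad for $G$, then for the grading by heights of roots modulo $p$, the variety $\mathcal N_1$ contains infinitely many $G_0$-orbits.
\end{itemize}
\end{thm}

The paper is organized as follows. Section \ref{sec:prelims} collects facts on closed orbits and proves two lemmas on torus actions. Theorem \ref{thm:weights} is proved in Section \ref{sec:steinberg}, together with a formula for the dimensions of stabilizers. In Section \ref{sec:rank} we prove Theorem \ref{thm:rank}. Section \ref{sec:applications} contains the proof of Corollary \ref{cor:classical} and applications to double cosets and to tuples. In Section \ref{sec:graded} we prove Theorem \ref{thm:graded}.

\section{Preliminaries}
\label{sec:prelims}

\subsection{Notation}
Varieties are reduced, but need not be irreducible. Stabilizers and intersections carry their reduced structure, and modules are rational and finite-dimensional. For an algebraic group $H$ we write $H^0$ for the identity component and $Y(H)$ for the set of cocharacters. If $H$ acts on $X$, then $X^H$ is the fixed point set and $C_H(y)$ is the stabilizer of $y$. Every affine $H$-variety is isomorphic to a closed $H$-stable subvariety of an $H$-module.

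Throughout, $G$ is connected and reductive. To $\lambda\in Y(G)$ we attach the parabolic subgroup $P_\lambda$ of those $g$ for which $c_\lambda(g)=\lim_{a\to0}\lambda(a)g\lambda(a)^{-1}$ exists. The map $c_\lambda$ takes values in the Levi subgroup $L_\lambda=C_G(\lambda(k^*))$. For a point $y$ of an affine $G$-variety, we abbreviate $\lim_{a\to0}\lambda(a)\cdot y$ to $\lim_\lambda y$. If this limit exists and $g\in P_\lambda$, then
\begin{equation}
\label{eqn:limit}
\textstyle\lim_\lambda(g\cdot y)=c_\lambda(g)\cdot\lim_\lambda y.
\end{equation}
If $Z$ is closed and stable under a parabolic subgroup $P$, then $G\cdot Z$ is closed, because $G/P$ is complete.

A prime is \emph{bad} for a simple group if it divides a coefficient of the highest root, and \emph{good} otherwise. It is \emph{very good} if it is good and, in type $A_{n-1}$, does not divide $n$. We count $p=0$ as very good.

\subsection{Closed Orbits}
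We use the following facts, which hold in every characteristic. Part (a) follows from geometric reductivity \cite[Ch.~1 and its appendix]{MFK}. Part (b) is due to Richardson \cite{rich77}. Part (c) is \cite[Thm.~C]{rich82}; see also \cite[Thm.~5.4]{BMRT}.

\begin{prop}
\label{prop:git}
Let $X$ be an affine $G$-variety.
\begin{itemize}
\item[(a)] Two disjoint closed $G$-stable subsets of $X$ are separated by an invariant function which is $0$ on one and $1$ on the other. Each orbit closure, and each fibre of $X\to X\quo G$, contains exactly one closed orbit.
\item[(b)] If $G\cdot y$ is closed, then $C_G(y)^0$ is reductive.
\item[(c)] If $S$ is a torus of $G$ and $y\in X^S$, then $G\cdot y$ is closed if and only if $C_G(S)\cdot y$ is closed.
\end{itemize}
\end{prop}

\subsection{Attracting Sets}
Let a torus $S$ act on an affine variety $X$. For $z\in X^S$ and $\lambda,\mu\in Y(S)$, put
\[
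\textstyle X_{\lambda,\mu}(z)=\{y\in X\mid\lim_\lambda y=\lim_\mu y=z\},
\qquad X_\lambda(z)=X_{\lambda,\lambda}(z).
\]
The first lemma is a variant of a result of Bia\l ynicki-Birula \cite{BB}.

\begin{lem}
\label{lem:cone}
The set $E=X_{\lambda,\mu}(z)$ is closed, and $\dim E\leq\dim(T_zX)_{\lambda,\mu}$. If equality holds, then $E$ is irreducible. Equality holds whenever $X$ is smooth at $z$.
\end{lem}

\begin{proof}
Embed $X$ in an $S$-module $V$. Translation by the fixed vector $z$ is equivariant, so we may take $z=0$. Then $E=X\cap V_{\lambda,\mu}$. Each irreducible component of $E$ is closed and $S$-stable, so it contains $0$. Also $T_0E\subseteq(T_0X)_{\lambda,\mu}$. This proves the inequality. In case of equality $E$ is smooth at $0$, so it has only one component.

Suppose $X$ is smooth at $0$. Choose linear forms on $V$ which are $S$-eigenvectors, and whose restrictions to $T_0X$ are independent with common kernel $(T_0X)_{\lambda,\mu}$. Their zero set in $X$ is smooth at $0$. Let $E'$ be its component through $0$. Then $E'$ is $S$-stable and $T_0E'=(T_0X)_{\lambda,\mu}$. Let $\mathfrak m$ be the ideal of $0$ in the domain $k[E']$. A non-zero $S$-eigenvector in $\mathfrak m$ has non-zero image in some $\mathfrak m^i/\mathfrak m^{i+1}$ with $i\geq1$. Its weight is therefore a sum of $i$ weights of $(T_0E')^*$, and so is negative on both $\lambda$ and $\mu$. Applying this to the coordinate functions of $V$ gives $E'\subseteq V_{\lambda,\mu}$. Hence $E'\subseteq E$, and equality holds.
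\end{proof}

The next lemma supplies the lower estimate (cf.\ \cite{DG}). It is essential that $Y$ may be singular.

\begin{lem}
\label{lem:graph}
Let $Y$ be an irreducible affine $S$-variety, let $z\in Y^S$ and let $\lambda\in Y(S)$. There is an irreducible closed subset $D\subseteq Y\times Y$ of dimension $\dim Y$ which contains $(z,z)$, such that for every $(y,y')\in D$ the limits $\lim_\lambda y$ and $\lim_{-\lambda}y'$ exist and are equal.
\end{lem}

\begin{proof}
Embed $Y$ in an $S$-module, and write $y=\sum_iy_i$, where $\lambda(a)\cdot y_i=a^iy_i$. Let $\Gamma$ be the closure in $Y\times Y\times\mathbb A^1$ of
\[
\{(y,\lambda(a)\cdot y,a)\mid y\in Y,\ a\in k^*\}.
\]
It is irreducible of dimension $\dim Y+1$, and it contains $(z,z,0)$. Let $D$ be a component through $(z,z)$ of the subset of $\Gamma$ defined by $a=0$. By Krull's principal ideal theorem, $\dim D=\dim Y$.

Every $(y,y',a)\in\Gamma$ satisfies $y'_i=a^iy_i$ for $i>0$, $y'_0=y_0$, and $y_i=a^{-i}y'_i$ for $i<0$. So for $(y,y')\in D$ we have $y_i=0$ for $i<0$ and $y'_i=0$ for $i>0$. Both limits therefore exist and equal $y_0$.
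\end{proof}

\section{Attracting Sets and the Steinberg Variety}
\label{sec:steinberg}

In this section $X$, $x$ and $S$ are as in Theorem \ref{thm:weights}, and we assume \eqref{eqn:star}. Put
\[
F=F_x,\qquad L=C_G(S),\qquad t=\dim L-\dim S.
\]
The group $L$ is connected and reductive, and it is normal of finite index in $N_G(S)$.

\begin{lem}
\label{lem:fixed}
We have $C_L(y)^0=S$ for all $y\in L\cdot x$. The variety $F^S$ is a finite union of closed $L$-orbits, each of dimension $t$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:git}(b), $S$ is a maximal torus of the reductive group $C_G(x)^0$, so $C_L(x)^0=S$. As $S$ is central in $L$, the first assertion follows, and $\dim L\cdot x=t$.

If $S$ fixes $g\cdot x$, then $g^{-1}Sg$ is a maximal torus of $C_G(x)$, so $g\in N_G(S)C_G(x)$. Thus $(G\cdot x)^S=N_G(S)\cdot x$ is a finite union of $L$-orbits of dimension $t$. Now let $y\in F^S$, and let $L\cdot y'$ be the closed orbit in $\overline{L\cdot y}$. By Proposition \ref{prop:git}(c), $G\cdot y'$ is closed, so $y'\in(G\cdot x)^S$. Since $\dim L\cdot y\leq t=\dim L\cdot y'$, we get $L\cdot y=L\cdot y'$.
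\end{proof}

Fix an embedding of $X$ in a $G$-module $V$. Call $\lambda\in Y(S)$ \emph{generic} if it pairs non-trivially with every non-zero weight of $S$ on $V\oplus\gg$. Generic cocharacters exist, and they are permuted by $N_G(S)$ and by $\lambda\mapsto-\lambda$. For generic $\lambda$ we have $L_\lambda=L$. Moreover $\lim_\lambda y$, when it exists, is the image of $y$ under the $L$-equivariant projection $V\to V^S$. Define
\[
\textstyle A_\lambda=\{y\in X\mid\lim_\lambda y\text{ exists and lies in }L\cdot x\}.
\]
This is a closed subset of $F$, and it is $P_\lambda$-stable by \eqref{eqn:limit}. If $Y\subseteq F$ is non-empty, closed and $G$-stable, then $x\in Y$, and $Y\cap A_\lambda$ maps $L$-equivariantly onto $L\cdot x$. Hence
\begin{equation}
\label{eqn:fibre}
\dim(Y\cap A_\lambda)=t+\dim Y_\lambda(x).
\end{equation}

Let $\lambda$ be generic and write $P=P_\lambda$ and $A=A_\lambda$. Note that
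\begin{equation}
\label{eqn:dimG}
\dim G-\dim S=2\dim G/P+t.
\end{equation}
Our substitute for Steinberg's variety of triples is the closed subvariety
\[
\St=\{(y,gP,g'P)\in F\times G/P\times G/P\mid y\in g\cdot A\cap g'\cdot A\}.
\]
If $w\in W_x$ is represented by $n\in N_G(S)\cap C_G(x)$, let $\St_w$ be the part of $\St$ lying over the $G$-orbit of $(P,nP)$. It is locally closed in $\St$.

\begin{prop}
\label{prop:steinberg}
The variety $\St$ is the disjoint union of the $\St_w$ for $w\in W_x$. We have $\dim\St_w\leq\dim G-\dim S$, and $\St_w$ is irreducible if equality holds.
\end{prop}

\begin{proof}
Let $T$ be a maximal torus of $L$; it contains $S$. By the Bruhat decomposition, every $G$-orbit in $G/P\times G/P$ contains a point $(P,nP)$ with $n\in N_G(T)$. Suppose there is some $y\in A\cap n\cdot A$, and put $\mu=n\lambda n^{-1}\in Y(T)$. Then $\overline{T\cdot y}$ contains the points
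\[
\textstyle y_1=\lim_\lambda y\in L\cdot x
\qquad\text{and}\qquad
y_2=\lim_\mu y\in nL\cdot x.
\]
By Lemma \ref{lem:fixed}, the stabilizer in $T$ of any point of the closed set $L\cdot x$ has identity component $S$. So all $T$-orbits in $L\cdot x$ have the same dimension, and they are closed. In the same way the $T$-orbits in $nL\cdot x$ are closed, and their stabilizers have identity component $nSn^{-1}$. Since $\overline{T\cdot y}$ contains only one closed orbit, $T\cdot y_1=T\cdot y_2$. It follows that $nSn^{-1}=S$. Thus $n$ normalizes $L$, and $L\cdot(n\cdot x)=nL\cdot x$ meets $L\cdot x$. So the coset $nL$ contains an element of $N_G(S)\cap C_G(x)$. This shows that the $\St_w$ cover $\St$.

They are disjoint. Indeed, each coset of $L$ in $N_G(S)$ is represented by an element $v$ of the Weyl group of $G$ which normalizes the Weyl group $W_L$ of $L$. The double coset $PvP$ determines $W_LvW_L=vW_L$, and $W_x$ embeds in $N_G(S)/L$.

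Now let $n\in N_G(S)\cap C_G(x)$ represent $w$. Then $\mu=n\lambda n^{-1}$ is a generic cocharacter of $S$, and $n\cdot A=A_\mu$. The fibre of $\St_w$ over $(P,nP)$ is
\[
A_\lambda\cap A_\mu=L\cdot E,\qquad\text{where }E=X_{\lambda,\mu}(x),
\]
and it has dimension $t+\dim E$. The stabilizer of $(P,nP)$ is $P_\lambda\cap P_\mu$, which has dimension $\dim L+\dim\gg_{\lambda,\mu}$. Therefore
\[
\dim\St_w=\dim G-\dim S+\dim E-\dim\gg_{\lambda,\mu}.
\]
By Lemma \ref{lem:cone} and \eqref{eqn:star}, we have $\dim E\leq\dim(T_xX)_{\lambda,\mu}\leq\dim\gg_{\lambda,\mu}$. This gives the bound. If the bound is attained, then $E$ is irreducible by Lemma \ref{lem:cone}, and hence so is $\St_w$, which is an image of $G\times E$.
\end{proof}

\begin{lem}
\label{lem:upper}
Let $Y$ be a non-empty closed $G$-stable subset of $F$. Then
\[
2\dim(Y\cap A_\lambda)\leq\dim Y+t
\]
for every generic $\lambda$.
\end{lem}

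\begin{proof}
Let $Z$ be an irreducible component of $Y\cap A$. It is stable under the connected group $P$. The variety $\widetilde Z=\{(y,gP)\mid y\in g\cdot Z\}$ is irreducible of dimension $\dim Z+\dim G/P$. It maps onto the closed subset $Y'=G\cdot Z$ of $Y$, and every fibre has dimension at least $\dim\widetilde Z-\dim Y'$. The fibre product $\widetilde Z\times_{Y'}\widetilde Z$ is contained in $\St$, so
\[
\dim\St\geq2\dim\widetilde Z-\dim Y'\geq2\dim Z+2\dim G/P-\dim Y.
\]
Now apply Proposition \ref{prop:steinberg} and \eqref{eqn:dimG}.
\end{proof}

The key point is that this upper bound is attained by every orbit. For $y\in F$, put
\[
\PP_y=\{gP\in G/P\mid y\in g\cdot A\}.
\]

\begin{thm}
\label{thm:half}
Let $y\in F$, let $\OO=G\cdot y$, and let $\lambda$ be generic. Then $\OO$ meets $A_\lambda$, and
\[
2\dim(\OO\cap A_\lambda)=\dim\OO+t,
\qquad
\dim C_G(y)=\dim S+2\dim\PP_y.
\]
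\end{thm}

\begin{proof}
Apply Lemma \ref{lem:graph} to $Y=\overline\OO$ and its fixed point $x$. Taking the common limit defines a morphism $D\to F^S$. Its image is irreducible and contains $x$, so it lies in $L\cdot x$ by Lemma \ref{lem:fixed}. Each fibre is contained in an $L$-translate of $Y_\lambda(x)\times Y_{-\lambda}(x)$. Using \eqref{eqn:fibre}, we obtain
\[
\dim\OO+t\leq2t+\dim Y_\lambda(x)+\dim Y_{-\lambda}(x)
=\dim(Y\cap A_\lambda)+\dim(Y\cap A_{-\lambda}).
\]
By Lemma \ref{lem:upper}, applied to $\lambda$ and to $-\lambda$, each of the last two terms is at most $\frac12(\dim\OO+t)$. Hence both are equal to this number.

The boundary $Y\setminus\OO$ is closed, $G$-stable and of smaller dimension than $\OO$. By Lemma \ref{lem:upper} again, its intersection with $A_\lambda$ is empty or has dimension less than $\frac12(\dim\OO+t)$. So $\OO$ meets $A_\lambda$, and the first formula holds.

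The two projections of $\{(y',gP)\in\OO\times G/P\mid y'\in g\cdot A\}$ show that
\[
\dim\OO+\dim\PP_y=\dim G/P+\dim(\OO\cap A).
\]
With the first formula and \eqref{eqn:dimG}, this yields
\begin{equation}
\label{eqn:relevant}
\dim\OO+2\dim\PP_y=\dim G-\dim S,
\end{equation}
which is the second formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
Let $\OO=G\cdot y$ be an orbit in $F$, and let $K$ be an irreducible component of $\PP_y$ of maximal dimension. Let $R$ be the closure in $\St$ of $G\cdot(\{y\}\times K\times K)$. Then $R$ is irreducible, and $\dim R\geq\dim G-\dim S$ by \eqref{eqn:relevant}. Some $\St_w$ contains a dense subset of $R$. By Proposition \ref{prop:steinberg}, this $\St_w$ is irreducible and its closure is $R$.

The image of $R$ in $F$ has closure $\overline\OO$, so $w$ determines $\OO$. Exchanging the two factors $G/P$ preserves $R$ and carries $\St_w$ to $\St_{w^{-1}}$. These two sets are then both open and dense in $R$. They meet, so $w=w^{-1}$. We have thus injected the set of orbits in $F$ into $\{w\in W_x\mid w^2=1\}$.
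\end{proof}

\begin{cor}
\label{cor:irreducible}
Suppose in addition that $X$ is smooth at $x$. Then $F_x$ is irreducible, and $\dim F_x=t+2\dim(T_xX)_{\lambda,\lambda}$ for every generic $\lambda$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:cone}, $X_\lambda(x)$ is irreducible of dimension $\dim(T_xX)_{\lambda,\lambda}$. Every orbit in $F$ meets $A_\lambda=L\cdot X_\lambda(x)$, so $F=G\cdot X_\lambda(x)$ is irreducible. By Theorem \ref{thm:weights} it has an open orbit $\OO$, and $\OO\cap A_\lambda$ is dense in $A_\lambda$. The formula follows from Theorem \ref{thm:half} and \eqref{eqn:fibre}.
\end{proof}

\section{Stabilizers of Generic Rank}
\label{sec:rank}

We now deduce \eqref{eqn:star} from the hypothesis of Theorem \ref{thm:rank}. The idea is to move $x$ through fixed points of $S$ until its fibre is a single orbit. That orbit may be inseparable, so its tangent weights need not occur in $\gg$. This does no harm, because purely inseparable maps preserve the dimensions of attracting sets.

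\begin{proof}[Proof of Theorem \ref{thm:rank}]
The singular locus of $X$ is closed, $G$-stable and disjoint from $G\cdot x$. Choose an invariant function which vanishes on it and takes the value $1$ at $x$. Removing the zero set of this function does not change $F_x$, so we may assume that $X$ is smooth. Embed $X$ in a $G$-module $V$.

We first find a suitable family of fixed points. Let $T$ be a maximal torus of $G$. The torus $C_T(v)^0$ depends only on the set of weights occurring in $v\in V$, so there are finitely many such tori. By our hypothesis and the irreducibility of $X$, there is a torus $S$ with $\dim S\geq\rank C_G(x)$, and an irreducible component $Z$ of $X^S$, such that $G\cdot Z$ is dense in $X$. The connected group $L=C_G(S)$ stabilizes $Z$.

Choose $\nu\in Y(S)$ pairing non-trivially with all non-zero weights of $S$ on $V\oplus\gg$. The set $Z^+=\{y\in X\mid\lim_\nu y\in Z\}$ is closed and $P_\nu$-stable, and it contains $Z$. So $G\cdot Z^+$ is closed and dense, and therefore equals $X$. Thus some point of $G\cdot x$ has a limit in $Z$. This limit lies in the closed set $G\cdot x$. After replacing $x$ by a conjugate, we may assume that $x\in Z$. Then $S$ is a maximal torus of $C_G(x)$. Put $t=\dim L-\dim S$. By Proposition \ref{prop:git}(b) and (c), $L\cdot x$ is closed of dimension $t$.

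Next we choose a general point of $Z$. The points of $Z$ whose $L$-orbits have dimension less than $t$ form a closed $L$-stable set disjoint from $L\cdot x$. Let $f\in k[Z]^L$ vanish on this set and satisfy $f(x)=1$, and put $Z_0=\{z\in Z\mid f(z)\neq0\}$. The closure of an $L$-orbit in $Z_0$ stays in $Z_0$, where all $L$-orbits have dimension $t$. So these orbits are closed. By Proposition \ref{prop:git}(c), $G\cdot z$ is closed for all $z\in Z_0$. Since $G\cdot Z_0$ is dense, we can choose $z\in Z_0$ whose $G$-orbit has the largest possible dimension. No other orbit can have $z$ in its closure, so $F_z=G\cdot z$. Also $C_L(z)^0=S$, so $S$ is a maximal torus of $C_G(z)$.

Let $\widetilde X=G/C_G(z)$, with base point $\tilde z$. The equivariant bijection $\varphi\colon\widetilde X\to G\cdot z$ is finite over a non-empty open set, and so it is finite by homogeneity. In particular, $\widetilde X$ is affine. Let $\lambda,\mu\in Y(S)$. The set $X_{\lambda,\mu}(z)$ is contained in $F_z=G\cdot z$. As $\varphi$ is proper and injective, the preimage of this set is $\widetilde X_{\lambda,\mu}(\tilde z)$. Applying Lemma \ref{lem:cone} to $X$ and to $\widetilde X$ gives
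\[
\dim(T_zX)_{\lambda,\mu}
=\dim X_{\lambda,\mu}(z)
=\dim\widetilde X_{\lambda,\mu}(\tilde z)
=\dim\bigl(\gg/\Lie C_G(z)\bigr)_{\lambda,\mu}
\leq\dim\gg_{\lambda,\mu}.
\]
So \eqref{eqn:star} holds at $z$.

The restriction of the tangent bundle of $X$ to $Z$ is the direct sum of its $S$-weight subbundles. Since $Z$ is connected, $T_xX\cong T_zX$ as $S$-modules. Hence \eqref{eqn:star} holds at $x$, and (a) follows from Theorem \ref{thm:weights}. Corollary \ref{cor:irreducible}, applied at $x$ and at $z$, shows that $F_x$ is irreducible and that $\dim F_x=\dim F_z=\dim G\cdot z$. This proves (b).
\end{proof}

Smoothness cannot be dropped from Theorem \ref{thm:rank}.

\begin{exmp}
\label{exmp:singular}
Let $G=\GL_2(k)$ act on $G^2$ by simultaneous conjugation. Let $T$ be the diagonal torus and let $X$ be the closure of $G\cdot T^2$. Then $X$ is irreducible, and the rank hypothesis holds at $x=(1,1)$. For $a\in k$, the pair $(g,1+a(g-1))$ lies in $X$ whenever both entries are invertible, because it does so when $g$ is diagonalizable. Taking $g\neq1$ unipotent and letting $a$ vary, we obtain pairwise non-conjugate points of $F_x$.
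\end{exmp}

\section{Conjugacy Classes and Nilpotent Orbits}
\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{cor:classical}]
(a). Let $H^0$ act on $H$ by conjugation. If a torus $S$ of $H$ centralizes $h\in H$, then translation by $h$ identifies $T_hH$ with $\Lie H$ as an $S$-module. So \eqref{eqn:star} holds at every closed orbit, and each fibre of $H\to H\quo H^0$ is a finite union of $H^0$-classes. The characteristic polynomial is constant on fibres. It remains to show that it takes a given value on only finitely many of them.

Fix a Borel subgroup $B=TU$ of $H^0$, with maximal torus $T$ and unipotent radical $U$. Put $N=N_H(B)\cap N_H(T)$, so that $N^0=T$ and $N_H(B)=UN$. Every element of $H$ normalizes a Borel subgroup of $H^0$ \cite[Thm.~7.2]{st68}, and is therefore $H^0$-conjugate to some $un$ with $u\in U$ and $n\in N$. The sum $\lambda$ of the positive coroots is centralized by $N$, and $\lim_\lambda un=n$. So every fibre meets one of the finitely many cosets $Tn$ in $N$.

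Since $n$ acts on $T$ with finite order, $T$ is the product of $C_T(n)^0$ and the subtorus $\{\tau n\tau^{-1}n^{-1}\mid\tau\in T\}$. Thus every element of $Tn$ is $T$-conjugate to $sn$ for some $s\in C_T(n)^0$. Let $\chi$ be a weight of $C_T(n)^0$ on $k^d$, and let $c$ be an eigenvalue of $n$ on the corresponding weight space. Then $\chi(s)c$ is an eigenvalue of $sn$. So the characteristic polynomial of $sn$ leaves finitely many possibilities for each $\chi(s)$, and hence for $s$.

(b). Let $T$ be a maximal torus of $G$. We claim that every fibre meets $V^T$. Let $\lambda\in Y(T)$ pair non-trivially with all roots, and put $B=P_\lambda$. Let $V'$ be the $B$-submodule of those $v\in V$ for which $\lim_\lambda v$ exists. Such a limit lies in $V^T$, so it is enough to show that $V=G\cdot V'$.

The vector bundle $\mathcal E=G\times^B(V/V')$ on $G/B$ is filtered by the line bundles attached to the weights of $V$ that are negative on $\lambda$. The tangent bundle is filtered by those attached to the roots that are negative on $\lambda$. Since $V$ is of root type, the top Chern class of $\mathcal E$ divides that of the tangent bundle in the rational Chow ring. The latter has degree $|N_G(T)/T|\neq0$. So the top Chern class of $\mathcal E$ is non-zero, and every section of $\mathcal E$ has a zero. For $v\in V$, a zero of the section $gB\mapsto[g,\,g^{-1}\cdot v+V']$ gives $v\in g\cdot V'$. This proves the claim.

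Now let $x\in V^T$. Its orbit is closed by Proposition \ref{prop:git}(c), and $T$ is a maximal torus of $C_G(x)$. As $T_xV=V$ is of root type, \eqref{eqn:star} holds. Apply Theorem \ref{thm:weights} and Corollary \ref{cor:irreducible}.
\end{proof}

\begin{rems}
(i). For $X=G$ and $x=1$, the set $A_\lambda$ is the unipotent radical of a Borel subgroup, and $\PP_u$ is the variety $\mathcal B_u$ of Borel subgroups containing $u$. Theorem \ref{thm:half} becomes the well-known formula $\dim C_G(u)=\rank G+2\dim\mathcal B_u$; see \cite{st76} and \cite{spalt}. We obtain its analogues for $\gg$ and $\gg^*$ at the same time.

(ii). For $X=\gg$, Corollary \ref{cor:irreducible} gives a nilpotent orbit of dimension $\dim G-\rank G$. This is a uniform proof that regular nilpotent elements exist in every characteristic (cf.\ \cite{springer} and \cite{keny}).

(iii). Theorem \ref{thm:weights} is more general than Theorem \ref{thm:rank}(a). For instance, the semisimple elements are not dense in $\Lie\SP_{2n}(k)$ when $p=2$ \cite[Thm.~1.1]{ST}, but this module is of root type. So is Kato's exotic module $k^{2n}\oplus\Lambda^2k^{2n}$ for $\SP_{2n}(k)$ \cite{kato}. So is any module with the same composition factors as a subquotient of $\gg$.
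\end{rems}

We record two consequences of Theorem \ref{thm:rank}. The first follows by letting $H\times K$ act on $G$ by left and right translation.

\begin{cor}
\label{cor:double}
Let $H$ and $K$ be connected reductive subgroups of $G$, and let $HgK$ be a closed double coset. Suppose that $\rank(H\cap yKy^{-1})\geq\rank(H\cap gKg^{-1})$ for all $y$ in a dense subset of $G$. Then $g$ lies in the closure of only finitely many $(H,K)$-double cosets.
\end{cor}

The second concerns tuples. By \cite[Thm.~1.5]{BMRT}, a $G$-class in $G^n$ can meet $H^n$ in infinitely many $H$-classes when $n>1$. This cannot happen inside a smooth family of constant rank. Recall that a subgroup of $H$ is \emph{$H$-completely reducible} if it lies in a Levi subgroup of each parabolic subgroup of $H$ that contains it.

\begin{cor}
\label{cor:tuples}
Let $H$ be a connected reductive subgroup of $G$, and let $X$ be a smooth irreducible closed subvariety of $H^n$ which is stable under simultaneous conjugation by $H$. Suppose that the tuples in $X$ which generate $H$-completely reducible subgroups are dense in $X$, and that their centralizers in $H$ all have the same rank. Then every $G$-class in $G^n$ meets $X$ in a finite union of $H$-classes.
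\end{cor}

\begin{proof}
The tuples in question are those with closed $H$-orbits \cite[Cor.~3.7]{BMR}. So Theorem \ref{thm:rank} applies at every closed orbit in $X$, and each fibre of $H^n\to H^n\quo H$ meets $X$ in finitely many $H$-classes. The morphism $H^n\quo H\to G^n\quo G$ is finite, by Vinberg \cite{vinberg96} for $p=0$ and by Martin \cite[Thm.~1.1]{martin} for $p>0$. Hence a $G$-class meets only finitely many of these fibres.
\end{proof}

\section{Gradings and Bad Primes}
\label{sec:graded}

In this section $G$ is simple of adjoint type. Given $\mu_m\to\Aut G$, the group $G_0$ is the identity component of the fixed subgroup scheme. It is smooth and reductive, with Lie algebra $\gg_0$ \cite[Props.~A.8.10 and A.8.12]{CGP}.

\begin{proof}[Proof of Theorem \ref{thm:graded}(a)]
By Corollary \ref{cor:classical}(b), $\mathcal N_1$ meets only finitely many $G$-orbits.

First suppose that $p\nmid m$. Let $\zeta\in k$ be a primitive $m$th root of unity, acting on $G$ as $\theta$. Extend the adjoint action to $G\rtimes\mu_m$ by letting $\zeta$ act on $\gg$ as $\zeta^{-1}d\theta$. The fixed space of $\mu_m$ is then $\gg_1$. Since $\mu_m$ is a linearly reductive finite group, each $G$-orbit meets this fixed space in finitely many $C_G(\theta)^0$-orbits, by \cite[Thm.~A]{rich82} or \cite[Thm.~5.4(b)]{BMRT}.

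Next suppose that $p$ is very good. Let $\OO$ be a $G$-orbit in $\gg$ and let $e\in\OO\cap\gg_1$. By \cite[Thm.~1.2]{BMRT} the orbit map is separable, so $T_e\OO=[\gg,e]$. Therefore
\[
T_e(\OO\cap\gg_1)\subseteq[\gg,e]\cap\gg_1=[\gg_0,e]\subseteq T_e(G_0\cdot e).
\]
Thus every $G_0$-orbit in $\OO\cap\gg_1$ is open in it, and there are finitely many.

The remaining case is $G=\PGL_n(k)$. The group $\Aut G$ acts on $\gl_n$, where for $n>2$ the inverse transpose acts as $y\mapsto-y^{\mathsf T}$. So $\gl_n$ is graded, compatibly with the projection $\gl_n\to\gg$. The $G$-orbits in $\gl_n$ are separable, because the centralizer of a matrix in $\GL_n(k)$ is open in its centralizer in $\gl_n$. By the tangent space argument just given, $G_0$ has finitely many orbits of nilpotent matrices in $(\gl_n)_1$. Now let $e\in\mathcal N_1$. By the Hilbert--Mumford theorem, $e\in\gg_{\lambda,\lambda}$ for some $\lambda\in Y(G_0)$. The projection $(\gl_n)_{\lambda,\lambda}\to\gg_{\lambda,\lambda}$ is an isomorphism of graded spaces. So $e$ is the image of a nilpotent matrix in $(\gl_n)_1$, and the result follows.
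\end{proof}

Now let $p$ be bad. Fix a Borel subgroup $B$, a maximal torus $T$ of $B$, and Chevalley root vectors $e_\alpha$. For $i>0$, let $\gg(i)$ be the span of the $e_\alpha$ with $\alpha$ of height $i$, and put $\uu=\bigoplus_{i>0}\gg(i)$. Let $\rho\in Y(T)$ pair to $1$ with every simple root. The restriction of $\rho$ to $\mu_p$ defines the grading by heights modulo $p$. Let $e$ be the sum of the $e_\alpha$ over the simple roots.

The next lemma is contained in Springer's calculation of the elementary divisors of $\ad e$ \cite{springer}. We give a short proof.

\begin{lem}
\label{lem:springer}
The subspace $[e,\gg(p)]$ is properly contained in $\gg(p+1)$.
\end{lem}

\begin{proof}
The difference $\dim\gg(i)-\dim\gg(i+1)$ is the multiplicity of $i$ as an exponent of the Weyl group \cite{kostant}. The lists of exponents in \cite[Planches II--IX]{bou} show that a bad prime is never an exponent. So it suffices to find a non-zero element of $\gg(p)$ which commutes with $e$.

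Suppose $G$ has type $G_2$ and $p=3$. Let $\alpha$ and $\beta$ be the short and long simple roots. Then $[e,e_{2\alpha+\beta}]=\pm3e_{3\alpha+\beta}=0$.

In every other case the Dynkin diagram contains a path with $p$ vertices $\alpha_1,\ldots,\alpha_p$. The element $e^{[p]}$ lies in $\gg(p)$ and commutes with $e$, so we need only show that $(\ad e)^p\neq0$. As $G$ is adjoint, there is an $h\in\Lie T$ with $[e,h]=e_{\alpha_1}$. Consider the coefficient of $e_{\alpha_1+\cdots+\alpha_p}$ in $(\ad e)^{p-1}e_{\alpha_1}$. Roots have connected support, so the only contribution comes from adding $\alpha_2,\ldots,\alpha_p$ in this order. Each structure constant involved is $\pm1$, since $\alpha_1+\cdots+\alpha_i-\alpha_{i+1}$ is not a root. Hence $(\ad e)^ph\neq0$.
\end{proof}

The reduction to a Borel subgroup in the next proof is the one used for $E_8$ in \cite[Prop.~3.3.1]{PT}.

\begin{proof}[Proof of Theorem \ref{thm:graded}(b)]
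For $v\in\gg(p+1)$, the element $e+v$ lies in $\gg_1$ and is contracted to $0$ by $\rho\in Y(G_0)$. So it lies in $\mathcal N_1$. By Lemma \ref{lem:springer}, it is enough to show that if $g\in G_0$ and $\Ad g(e+v)=e+v'$ with $v,v'\in\gg(p+1)$, then $v'-v\in[e,\gg(p)]$.

Write $g=bnb'$ with $b,b'\in B$ and $n\in N_G(T)$. The element $\Ad b'(e+v)$ has a non-zero coefficient at every simple root, and $\Ad n$ carries it into $\uu$. So $n$ sends all simple roots to positive roots, and $n\in T$. Hence $g\in B\cap G_0=TU_0$, where $U_0$ is generated by the positive root subgroups of height divisible by $p$. Comparing components in $\gg(1)$ shows that the $T$-component of $g$ is killed by every simple root. It is trivial because $G$ is adjoint. Thus $g\in U_0$, and so
\[
\Ad g(e+v)\equiv e+v+[y,e]\quad\Bigl(\operatorname{mod}\ \bigoplus_{i>p+1}\gg(i)\Bigr)
\]
for some $y\in\gg(p)$. Therefore $v'-v=[y,e]$, as required.
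\end{proof}

The module $\gg_1$ in Theorem \ref{thm:graded}(b) has the same weights as its counterpart in characteristic zero, whose nullcone is a finite union of orbits. So the weights of a module do not in general decide whether its nullcone has finitely many orbits. Theorem \ref{thm:weights} shows that under condition \eqref{eqn:star} they do.

\end{document}
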